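# Nonlinear Landau damping near inhomogeneous steady states of the Vlasov–HMF model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping and scattering, for all time, near spatially inhomogeneous steady states of the Vlasov–HMF equation whose particles are trapped. The perturbations are even and of any Gevrey class. If the data are constant near the elliptic point, their support may be any compact set inside the separatrix. Otherwise, under an explicit support condition, the magnetization converges at the linear rate $t^{-3}$. We also show that without a support condition the $t^{-3}$ estimate is false.

## 1. Introduction

For even densities, $f(t,x,v)=f(t,-x,-v)$ on $\mathbb T\times\mathbb R$, the attractive Vlasov–HMF equation is
$$\partial_tf+v\partial_xf-M(t)\sin x\,\partial_vf=0,\qquad M(t)=\iint\cos x\,f\,dx\,dv.\tag{1}$$
Smooth, compactly supported even data have unique global solutions. Let $h_\mu=v^2/2+\mu(1-\cos x)$, with flow $\psi^\mu_t$. Then $f_*=G(h_\mu)$ is an inhomogeneous steady state if $\iint\cos x\,f_*=\mu>0$.

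**Previous results.** Near *homogeneous* states, nonlinear Landau damping was proved by Mouhot and Villani [1]; see also [2]. For (1) it holds in Sobolev spaces [3] and survives time splitting [4].

Near *inhomogeneous* states, Barré, Olivetti and Yamaguchi [5] found that linear damping is only algebraic, and nonlinear algebraic relaxation was suggested as a conjecture in [6]. Faou, Horsin and Rousset [7] proved the linear rate $t^{-3}$ and left the nonlinear problem open. See [8] for further linear theory and [9] for orbital stability.

The best nonlinear damping result is due to Faou, Rousset and Seetohul [10]. It treats even Sobolev perturbations of size $\varepsilon$, for states that are supported inside the separatrix and constant near the elliptic point. The perturbation must avoid that point, and the result holds for $t\lesssim1/\varepsilon$. The authors note that, because of echoes, it is unclear whether even analyticity would give longer times. Chaturvedi and Luk [11] have a comparable finite-time result in a Kepler potential.

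**Results.** By scaling, take $\mu=1$. Inside the separatrix, that is in the *eye* $\{h_1<2\}$, orbits have frequency
$$\nu=\frac{\pi}{2\mathbf K(\sqrt{h_1/2})},$$
where $\mathbf K$ is the complete elliptic integral. It decreases from $1$ at the centre to $0$ at the separatrix. We assume the Penrose condition of [7, 10]:
$$D(z):=1-\int_0^\infty e^{-zt}\iint G'(h_1)\,v\sin x\;(\cos x)\circ\psi^1_t\,dx\,dv\,dt\ne0\quad\text{for }\operatorname{Re}z\ge0.\tag{P}$$
Put $\|f\|_{\gamma,R}=\sup_\beta\|\partial^\beta f\|_\infty/(R^{|\beta|}\beta!^\gamma)$.

**Theorem 1.** *Fix $\gamma>1$, $R>0$ and $\nu_0\in(0,1)$. Let $f_*=G(h_1)$ be a steady state satisfying (P), with $\|f_*\|_{\gamma,R}<\infty$. Let $f^{\rm in}$ be even, with $\|f^{\rm in}-f_*\|_{\gamma,R}\le\varepsilon$. Suppose both are supported in $\{\nu\ge\nu_0\}$, and that one of the following holds.*

* *(A) $\nu_0>2/3$. In this case put $p=3$.*
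* *(B) $f_*$ and $f^{\rm in}$ are constant on a fixed neighbourhood of the centre. In this case fix any $p\ge3$.*

*There are $\varepsilon_0,C>0$, independent of $f^{\rm in}$, with the following property. If $\varepsilon\le\varepsilon_0$, there exist $M_\infty=1+O(\varepsilon)$ and a continuous $f_\infty$ such that, for all $t\ge0$,*
$$|M(t)-M_\infty|\le C\varepsilon\langle t\rangle^{-p},\qquad\|f(t)\circ\psi_t^{M_\infty}-f_\infty\|_\infty\le C\varepsilon\langle t\rangle^{2-p}.$$
*Moreover, $f(t)$ converges weakly to a steady state with magnetization $M_\infty$.*

Case (B) is the geometric setting of [10], now for all time in Gevrey regularity. Case (A) includes the elliptic point and allows oscillation amplitudes up to about $132^\circ$. Some support condition is necessary there:

**Theorem 2.** *Let $f_*$ be as in case (A). There is an even Gevrey function $f_1\ge0$, supported in $\{\nu>2/5\}$, such that the solutions with data $f_*+\varepsilon f_1$ satisfy*
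$$\lim_{\varepsilon\to0}\ \varepsilon^{-1}\inf_{\mu}\ \sup_{t\ge0}\ \langle t\rangle^3|M(t)-\mu|=\infty.$$

Theorem 2 concerns the estimate and does not exclude convergence. We do not treat non-even data or supports that meet the separatrix.

**Idea of the proof.** As in [1], an echo amplifies the field by a factor $t$. Here the field is a single scalar, so we decompose it in *temporal* frequency $\lambda$. Two resonance relations, coming from time translation and time dilation, show that each echo lowers $|\lambda|$ by at least one orbital frequency. We therefore propagate a decay rate that increases with $|\lambda|$, with slope $b>1/\nu_0$. In suitable time units the elliptic point emits tails $t^{-2k-1}e^{ikt}$. These fit our norms when $b<3/2$, which gives the number $2/3$.

## 2. Coordinates and examples

As in [10], the magnetization must be modulated. For $\mu$ near $1$, to be determined, set
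$$F(t,x,v)=\mu^{-1/2}f\big(t/(2\sqrt\mu),x,\sqrt\mu\,v\big),\qquad m(t)=M\big(t/(2\sqrt\mu)\big)/\mu-1.$$
Write $F^{\rm in}=F(0)$, $F_*=f_*$, $\Gamma=\cos x$ and $\langle F,A\rangle=\iint FA$. Then (1) becomes the transport equation
$$\partial_tF+LF+mXF=0,\qquad L=\tfrac12(v\partial_x-\sin x\,\partial_v),\quad X=-\tfrac12\sin x\,\partial_v,\tag{2}$$
with the constraint $1+m=\langle F,\Gamma\rangle$.

Let $\theta$ be the pendulum's angle variable. Classically, $z=\sqrt{h_1}\,e^{i\theta}$ is a real-analytic coordinate on the eye, and $\nu$ is analytic in $|z|^2$ with nonzero derivative. Even functions are functions of $\varphi=2\theta$ and $\nu$. Put $y=1-\nu$ and $A=\sum A_k(\nu)e^{ik\varphi}$. Then
$$L=\nu\partial_\varphi,\qquad\langle F,A\rangle=\sum_k\int_{\nu\le1}F_{-k}A_k\,\varpi\,d\nu,\qquad X=X^\varphi\partial_\varphi+X^\nu\partial_\nu=\frac{\rm const}{\varpi}(\Gamma_\nu\partial_\varphi-\Gamma_\varphi\partial_\nu),$$
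where $\varpi(\nu)>0$ is analytic up to $\nu=1$.

Fix $0<\nu_-<\nu_0$, with $\nu_->2/3$ in case (A). If $A$ is even and analytic in the eye, its Taylor series in $(z,\bar z)$ shows that, on a complex neighbourhood of $[\nu_-,1]$,
$$|A_k(\nu)|\le C\min\big(e^{-c|k|},(C|y|)^{|k|}\big).\tag{3}$$
This bound holds for $X^\nu$ and $yX^\varphi$. Also $X_0^\nu=0$ and $|X^\varphi_k|\le Ce^{-c|k|}$.

Even Gevrey functions remain Gevrey in $(\varphi,\nu)$ up to $\nu=1$, with index $2\gamma$. This follows from Whitney's inequality $|\Phi^{(n)}|\le\frac{n!}{(2n)!}\sup|\partial_r^{2n}\Phi(r^2)|$. In such a norm, $F^{\rm in}-F_*=O(\varepsilon+|\mu-1|)$.

When $A_0=0$, define
$$u_A(t)=\langle F(t),A\rangle,\qquad K_A(\tau)=-\langle XF_*,e^{\tau L}A\rangle\mathbf 1_{\tau\ge0}.$$
By (3) and integration by parts, $K_A=O(\langle\tau\rangle^{-3})$. For $K=K_{\Gamma-\Gamma_0}$ we have
$$D(2z)=1-\int_0^\infty e^{-z\tau}K\,d\tau=1+\sum_{k\ne0}\iint G'(h_1)|\Gamma_k|^2\frac{k^2\nu^2}{z^2+k^2\nu^2}.\tag{4}$$
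The Fourier series of $\operatorname{sn}^2$ shows that $\Gamma_k(\nu)\ne0$ for $k\ne0$ and $0<\nu<1$; see [10, §2].

**Examples.** Suppose $G'<0$ on $(E_1,E)$ and $G'=0$ outside $[E_1,E]$, with $G(E)=0$ and $E<2$. Then (P) holds if
$$\iint|G'(h_1)|\,(\Gamma-\Gamma_0)^2\frac{\nu^2}{\nu^2-\nu(E)^2}<1.$$
Indeed, (4) has nonzero imaginary part if $z^2\notin\mathbb R$. By Plemelj's formula, the same holds if $z=i\lambda$ with $|\lambda|$ in an open band $(k\nu(E),k\nu(E_1))$. At all other points (4) is positive.

Now take $G'(h)=-a_\beta e^{-\beta h-1/(E-h)}\phi(\beta h)$ for $h<E$. Use $\phi=1$ for case (A) and $\phi(r)=e^{-1/(r-1)}\mathbf 1_{r>1}$ for case (B). The normalization $\mu=1$ gives $a_\beta\asymp\beta^2$, so the integral above is $O(1/\beta)$. Thus both cases of Theorem 1 have examples, for every permitted $\nu_0$.

## 3. The main estimate

Choose $\delta\in(0,1/10)$ and $b$ with $b\nu_-\ge1+\delta$, and define an operator $P$, as follows:

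* in case (A), $b\le3/2-2\delta$ and $P=1+\partial_t^2$;
* in case (B), $b\nu_-\ge p$ and $P=1$.

Then fix $\kappa\ll\delta/b$ and $\sigma\ll\kappa/\gamma$. Constants in exponents $O(\kappa)$ depend only on $b$.

Let $\vartheta\ge0$ be Gevrey-2, supported in $[-1,1]$, with $\sum_{q\in\mathbb Z}\vartheta(\cdot-q)=1$. For $\lambda\in\kappa\mathbb Z$, let $\Pi_\lambda$ be the Fourier multiplier $\vartheta((\cdot-\lambda)/\kappa)$ in time. It acts on functions extended by zero to $t<0$, and its kernel is $O(e^{-c\sqrt{|t|}})$. Set
$$[u](t)=t^2|Pu(t)|+t^{3/2}\big(|u(t)|+|u'(t)|\big),$$
$$w(t,\lambda)=W_t(t\lambda^+),\qquad\lambda^+=\max(|\lambda|,\nu_-),\qquad W_t(\xi)=\min\Big(\frac{b\log t}{t}\xi,\ \xi^\sigma\Big).$$
For $t\ge3$, $W_t$ is concave and subadditive in $\xi$ and decreases with $t$, while $w$ increases with $t$.

Let $S=\{t\in\mathbb C:\operatorname{dist}(t,\mathbb R_+)<c_0\}$, and let $\eta$ be small. We consider fields $m$, holomorphic on $S$ and real on the real axis, such that
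$$|m|\le\eta\ \text{ on }S,\qquad[\Pi_\lambda m](t)\le\eta\,t^{-\delta}e^{-w(t,\lambda)}\quad\text{for }t\ge3,\ |\lambda|\le t^{3\sigma}.\tag{H}$$

Suppose $u$ is holomorphic and $O(\eta)$ on $S$. Its product with a Gevrey-2 cutoff to $[t/2,2t]$ has Fourier transform $O(\eta te^{-c\sqrt{|\cdot|}})$. Hence, for $|\lambda|,\Lambda\le t$,
$$[\Pi_\lambda u](t)\lesssim\eta t^Ce^{-c\sqrt{|\lambda|}},\qquad\Big[u-\sum_{|\lambda|\le\Lambda}\Pi_\lambda u\Big](t)\lesssim\eta t^Ce^{-c\sqrt\Lambda}.\tag{5}$$
When $|\lambda|\ge t^{3\sigma}$ we have $w\le|\lambda|^{1/3+\sigma}$. So for large $t$ the bound in (H) holds for all $|\lambda|\le t$. Summing over $\lambda$ gives $[m]\lesssim\eta t^{-\delta-b\nu_-}$. In particular,
$$|Pm|\lesssim\eta\langle t\rangle^{-3-2\delta},\qquad|m|+|m'|\lesssim\eta\langle t\rangle^{-5/2-2\delta}.\tag{6}$$

In §§3–5, $F$ solves the *linear* equation (2) with such a field $m$, and $\varepsilon+|\mu-1|\lesssim\eta$. Since $X^\nu=O(y)$, the variable $y$ changes along characteristics by a factor $1+O(\eta)$. So supports stay in $\{\nu>\nu_-\}$. Also
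$$\|F(t)-F_*\|_\infty\le\|F^{\rm in}-F_*\|_\infty+C\int_0^t|m|\lesssim\eta.\tag{7}$$

**Proposition 3.** *Let $A$ be even and analytic with $A_0=0$, and let $K^\flat=K_A\mathbf 1_{[0,\tau_0]}$. For $T$ large, independently of $\eta$, and $|\lambda|\le T^{7\sigma}$,*
$$[\Pi_\lambda(u_A-K^\flat*m)](T)\le\big(2\|K_A-K^\flat\|_{L^1}+C\eta+CT^{-\delta/4}\big)\,\eta\,T^{-\delta}e^{-w(T,\lambda)}.$$

Throughout the proof,
$$T_1=T^{1-\kappa},\qquad\Delta=T^{\kappa/4},\qquad J=[T-\Delta,T+\Delta],\qquad N=\lceil T^{2\sigma}\rceil.$$
Let $\chi=\sum_{q\ge2}\vartheta(\cdot-q)$, which is $0$ below $1$ and $1$ above $2$. Put
$$m^+(s)=\chi(s/T_1)m(s),\qquad\chi^{\rm out}=\chi(T_1y),\qquad\chi^{\rm in}=1-\chi^{\rm out}.$$

## 4. Characteristics

### A normal form

In case (A), let $B=(1+L^2)^{-1}X^\nu$, so that $B_k=X^\nu_k/(1-k^2\nu^2)$. This is analytic near $[\nu_-,1]$, because $X^\nu_{\pm1}(1)=0$ and $\nu_->1/2$. Put $E=m'B-mLB$. In case (B), put $B=X^\nu$ and $E=0$. In both cases $B_0=0$, and along characteristics
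$$\frac d{ds}(\nu+E)=(Pm)B+m\,XE.$$

Given a reference time $t_*$, write a characteristic as $(\varphi+\nu(s-t_*)+\Theta(s),\ \nu+Y(s))$. Fix a smooth cutoff $\chi_0(\nu)$, equal to $1$ on $[\nu_-,1]$ and supported in the domain of analyticity. Let $U[s]$ denote $\chi_0(\nu)$ times the value of $U$ on the characteristic. For $\nu\in[\nu_-,1]$ the equations of motion are
$$Y=Z-E[s],\qquad Z'=\big((Pm)B+mXE\big)[s],\qquad\Theta'=Z-E[s]+mX^\varphi[s].\tag{8}$$

We solve (8) in the norm
$$\|H\|_\alpha=\sup_{\varphi,\xi}\langle\xi\rangle^\alpha|\widehat H(\varphi,\xi)|,\qquad\alpha>1,$$
where the Fourier transform is in $\nu$. Up to a constant, this is a Banach algebra norm that dominates the sup norm.

For analytic $U$ and small $\|\Theta\|_\alpha+\|Y\|_\alpha$, Taylor expansion gives
$$U[s]=\sum_ke^{ik\nu(s-t_*)}U_k[s],\qquad\|U_k[s]\|_\alpha\lesssim e^{-c|k|},\tag{9}$$
with $U_k[s]$ holomorphic in $(\Theta,Y)$. Consequently, for $\Lambda\ge1$ and bounded $a$,
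$$\|U[s]\|_\alpha\lesssim\langle s-t_*\rangle^\alpha,\qquad\Big\|\int_{|s-t_*|\le\Lambda}a(s)U[s]\,ds\Big\|_\alpha\lesssim\Lambda^\alpha\|a\|_\infty.\tag{10}$$
The second bound follows from $\int_{|s|\le\Lambda}\langle\xi-ks\rangle^{-\alpha}ds\lesssim(\langle k\rangle\Lambda)^\alpha\langle\xi\rangle^{-\alpha}$. The same bounds hold for Lipschitz constants with respect to $(\Theta,Y)$.

### Absorbing the early field

Transport $F^{\rm in}$ to time $2T_1$ with the field $m$, and then back to time $0$ with the field $m^+$. Call the result $g$. For $t\ge2T_1$, $F(t)$ is exactly the solution of (2) with datum $g$ and field $m^+$.

**Lemma 4.**

* *(a) $|\partial_\nu^r(g-F_*)|\le\eta\,C^{r+1}r!^{2\gamma}T_1^r$ for all $r\ge0$.*
* *(b) $g-F_*$ and $\partial_\nu(g-F_*)$ have extensions to $\nu\in\mathbb R$ with $\|\cdot\|_{1+\delta}\lesssim\eta$.*
* *(c) $\|\chi^{\rm out}g_j^{(r)}\|_{1+\kappa}\lesssim T^{\kappa+\max(r-1,0)}$ for all $j$ and all $r\le N$.*

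*Proof.* Take $t_*=0$. Follow the characteristic from $(\varphi,\nu)$ forward with $m^+$, and then backward with $m$. At the end of this path, $g=F^{\rm in}(\varphi+\Theta,\nu+Y)$.

(a) Let $\nu$ be complex, within $c/T_1$ of $[\nu_-,1]$. By (6), on both legs $|Y(s)|\lesssim\eta\langle s\rangle^{-3/2}$ and $|\Theta|\lesssim\eta$. So the path stays in the domain of analyticity. Cauchy's estimates and composition with a Gevrey function give (a).

(b) Take $\alpha=2+\delta$. The field $m^+$ also satisfies (6), and $Z$ is continuous at the turning time. Applying (10) on dyadic intervals gives $\|Z(s)\|_\alpha\lesssim\eta\langle s\rangle^{-1-\delta}$ on both legs. The term $E[s]$, and the dyadic integrals of $E[s]$ and $mX^\varphi[s]$, are $O(\eta\langle s\rangle^{-1/2})$. Thus (8) is a contraction, and $\|\Theta\|_\alpha+\|Y\|_\alpha\lesssim\eta$.

Extend the data smoothly across $\nu=1$. For each $\varphi$, the functions $\Theta$ and $Y$ are $O(\eta)$ in $H^{3/2}(\mathbb R)$. Composition with smooth functions is locally Lipschitz on that space, and compactly supported $H^{3/2}$ functions have finite $\|\cdot\|_{1+\delta}$. Since $\|\partial_\nu\Theta\|_{1+\delta}+\|\partial_\nu Y\|_{1+\delta}\lesssim\eta$, the chain rule gives (b).

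(c) We have $\|\chi_0\chi^{\rm out}\|_{1+\kappa}\lesssim T^\kappa$, which settles $r\le1$. For $r\ge2$, note that the Fourier transform of $\chi^{\rm out}g_j^{(r)}$ is bounded, by (a), by $T^{C(r+1)}\exp(-c(|\xi|/T_1)^{1/2\gamma})$. This suffices for $|\xi|\ge T^{1-\kappa/2}$. For smaller $\xi$, use
$$\chi^{\rm out}g_j^{(r)}=\sum_l\binom{r-1}{l}(-1)^l\,\partial_\nu^{r-1-l}\big((\partial_\nu^l\chi^{\rm out})\,g_j'\big)$$
together with (b) and $\|\chi_0\partial_\nu^l\chi^{\rm out}\|_{1+\kappa}\lesssim T^{\kappa+(1-\kappa/2)l}$ for $l\le N$. ∎

## 5. Proof of Proposition 3

Fix $\lambda$ and write $w=w(T,\lambda)$. Call a quantity *negligible* if it is $O(\eta\exp(-T^{2\sigma}))$. Such terms are harmless, because $w=o(T^{2\sigma})$. A sum of $T^{CN}$ terms of size $\eta T^{CN}\exp(-cT^{3\sigma})$ is negligible.

Put $|u|_\lambda=[\Pi_\lambda(\mathbf 1_Ju)](T)$. For $u=O(\eta)$, inserting $\mathbf 1_J$ causes a negligible error. Placing derivatives on the kernel or on $u$ gives
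$$|u|_\lambda\lesssim T^{2+\kappa}\sup_J|u|,\qquad|u|_\lambda\lesssim\sup_J[u].\tag{11}$$

**Lemma 5.** *Suppose $|a^{(r)}|\le r!\,T^{-\kappa r/2}$ on $J$ for $r\le r_0=\lceil T^{3\sigma}\rceil$. If $|\lambda'-\lambda|>\kappa$, then $|a\,e^{i\lambda't}|_\lambda\lesssim\exp(-T^{3\sigma})$.*

*Proof.* Replace $a$ by its Taylor polynomial at $T$ of degree less than $r_0$. The error on $J$ is at most $T^{-\kappa r_0/4}$. The operator $\Pi_\lambda$ annihilates any polynomial times $e^{i\lambda't}$ on $\mathbb R$. Outside $J$ the polynomial is at most $r_0(|t-T|/\Delta)^{r_0}$. The decay of the kernel dominates this, since $r_0\ll\sqrt\Delta$. ∎

### 5.1 The expansion

Let $\tilde A$ be $\chi^{\rm out}A$ or $\chi^{\rm in}A$. Iterate $N$ times the identity
$$\langle F(t),\tilde A\rangle=\langle F(t_0),e^{(t-t_0)L}\tilde A\rangle+\int_{t_0}^tm(s)\langle F(s),Xe^{(t-s)L}\tilde A\rangle\,ds.\tag{12}$$
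Write $s_0=t$, $\mathbf k=(k_0,\dots,k_n)$, $|\mathbf k|=\sum|k_l|$ and $j=-\sum k_l$. The term of order $n$ is
$$\sum_{\mathbf k,\ k_0\ne0}\ \int_{t>s_1>\dots>s_n>t_0}\prod_{l=1}^nm(s_l)\int F_j(t_0,\nu)\,a_{\mathbf k}\,e^{i\nu\sum_{l\ge0}k_l(s_l-t_0)}\varpi\,d\nu\,ds.\tag{13}$$
Here $a_{\mathbf k}=a^{n}$, where $a^{0}=\tilde A_{k_0}$ and
$$a^{l}=iX^\varphi_{k_l}\sum_{r<l}k_r\,a^{l-1}+X^\nu_{k_l}\Big(\partial_\nu+i\sum_{r<l}k_r(s_r-s_l)\Big)a^{l-1}.$$

Thus $a_{\mathbf k}$ is a polynomial of degree at most $n$ in the times. It is a sum of at most $(Cn)^n$ products, each containing at most $n$ derivatives or time factors in total. For $n\le N$, (3) gives
$$|a_{\mathbf k}|\le T^{n+\kappa(n+1)}e^{-c|\mathbf k|}.\tag{14}$$
Up to order $r_0$, each $\nu$-derivative of $g_ja_{\mathbf k}\varpi$ costs at most a factor $T_1T^{\kappa/4}$. This uses Lemma 4(a) and $\sigma\ll\kappa/\gamma$.

For $\chi^{\rm out}A$ we take $t_0=0$, datum $g$ and field $m^+$. For $\chi^{\rm in}A$ we take $t_0=T-\Delta$ and field $m$. In both cases the field has $L^1$ norm $O(\eta T_1^{-3/2})$, so the remainder of order $N$ is negligible. By (5) and (14), we may also discard the frequencies of $m$ above $T^{6\sigma}$ and the modes $|j|>T^{3\sigma}$.

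### 5.2 Away from the centre

The term $n=0$ is negligible by Lemma 4(a) and integration by parts in $\nu$.

For $n\ge1$, split $m^+$ into at most $T^{2\kappa}$ relevant *packets*
$$m_l(s)=\vartheta(s/T_1-q_l)\,\Pi_{\lambda_l}m(s),\qquad q_l\ge2,\quad|\lambda_l|\le T^{6\sigma}.$$
Give each packet the time $t_l=\min((q_l-1)T_1,T)$ and the weight $w_l=w(t_l,\lambda_l)$. Define
$$\|m\|_*=\sup_{[0,2T]}\big(T^2|Pm|+T^{3/2}|m|+T^{3/2}|m'|\big).$$
By (H),
$$\|m_l\|_*\le\eta\,T^{-\delta+O(\kappa)}e^{-w_l}.\tag{15}$$
Let $I_{n,j}(m_1,\dots,m_n)$ be the symmetric multilinear form given by the part of (13) with fixed $j$.

**Lemma 6 (resonances).** *We have $|I_{n,j}(m_1,\dots,m_n)|_\lambda\le\eta T^{CN}\exp(-T^{3\sigma})$ unless both*
$$\Big|\lambda-\sum\lambda_lt_l/T\Big|\le3\kappa n\tag{R1}$$
*and*
$$\Big|\lambda-\sum\lambda_l+j\nu\Big|\le3\kappa n\quad\text{for some }\nu\in[\nu_-,1].\tag{R2}$$

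*Proof.* Each $\Pi_{\lambda_l}m$ is a superposition, of total mass $O(\eta)$, of waves $e^{i\lambda_l's}$ with $|\lambda_l'-\lambda_l|\le\kappa$.

First substitute $s_l=tu_l$ and $\nu=\nu'T/t$ in (13). The integrand has compact support in $\nu\in(\nu_-,1)$, so the new domain is independent of $t$. So is the phase $\nu\sum k_ls_l$. For fixed $(u,\nu')$, the integrand is $e^{it\sum\lambda_l'u_l}$ times an amplitude. After division by $T^{CN}e^{-c|\mathbf k|}$, this amplitude satisfies the hypothesis of Lemma 5, because a $t$-derivative costs $O(T^{-1}T_1T^{\kappa/4})$. Since $u_l=t_l/T+O(T^{-\kappa})$, we obtain (R1).

Next substitute $s_l=t-r_l$, keeping $\nu$ fixed. The packets vanish near $s=0$, so the domain can again be taken independent of $t$. The frequency is now $\sum\lambda_l'-j\nu$, and Lemma 5 gives (R2). ∎

**Lemma 7 (size).** *For $t\in J$, $1\le n\le N$ and $|j|\le T^{3\sigma}$,*
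$$|I_{n,j}(m_1,\dots,m_n)(t)|\le T^{O(\kappa n)}\prod\|m_l\|_*\times\begin{cases}T^{-1},&j\ne0,\\T^{-2},&j=0,\ n\ge2.\end{cases}$$

*Proof.* In this proof $m$ is any complex $C^2$ field that vanishes near $0$, with $\|m\|_*\le T^{-2\kappa}$. Take $\alpha=1+\kappa$ and $t_*=t$. Solve (8) backward from $\Theta(t)=0$ and $Z(t)=E_t:=\chi_0E(t,\varphi,\nu)$. By (10) this is a contraction, with
$$\|E_t\|_\alpha\lesssim T^{-3/2},\qquad\|E[s]\|_\alpha\lesssim T^{-1/2},\qquad\|Z\|_\alpha\lesssim T^{-1-\kappa},\qquad\|\Theta\|_\alpha\lesssim T^{-\kappa}.$$
The solution is holomorphic in $m$, and $Y(0)=Z(0)$.

For real $m$, the solution of (2) with datum $g_je^{ij\varphi}$ equals $g_j(\nu+Y(0))e^{ij(\varphi-\nu t+\Theta(0))}$. Therefore $I_{n,j}(m,\dots,m)$ is the degree $n$ Taylor term of the holomorphic functional
$$V(m)=\frac1{2\pi}\iint\chi^{\rm out}A\,e^{ij(\varphi-\nu t+\Theta(0))}\sum_{r\le n}g_j^{(r)}\frac{Y(0)^r}{r!}\,\varpi\,d\varphi\,d\nu.$$
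By Cauchy's estimate and polarization, the corresponding symmetric form has norm at most $(eT^{2\kappa})^n\sup|V|$.

If $j\ne0$, then $V$ is a Fourier transform at $\xi=jt$, averaged in $\varphi$. By Lemma 4(c), the transformed function has $\|\cdot\|_\alpha\lesssim T^\kappa$. Hence $|V|\lesssim T^{-1}$.

If $j=0$, first replace $Y(0)$ by $E_t$, which is linear in $m$. The degree $n$ term is then at most $C^nT^{\kappa+n-1-3n/2}$, which suffices for $n\ge2$. The error in this replacement is $\iint(Y(0)-E_t)H$ with $\|H\|_\alpha\lesssim T^\kappa$. Use (8), (9) and $B_0=0$ to bound it by
$$CT^\kappa\int_0^t\big(|Pm(s)|\langle t-s\rangle^{-\alpha}+T^{-3}\big)ds\lesssim T^{-2+\kappa}.\qquad∎$$

**Lemma 8 (weights).** *Assume (R1), and let $\Omega=\sum w_l-w$. Then $\Omega\ge-O(\kappa n)\log T$.*

*Suppose in addition that (R2) holds with $j\ne0$, and that either $n\ge2$ or $\nu_--\kappa\le|\lambda|\le\log^2T$. Then*
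$$\Omega\ge(1+\delta-O(\kappa n))\log T.$$

*Proof.* We ignore errors $O(\kappa n)\log T$. Every packet has $w_l\ge b\nu_-(1-\kappa)\log T$. If $|\lambda|<\nu_--\kappa$, then $w=b\nu_-\log T$, and both claims follow.

Otherwise put $\xi_l=t_l\lambda_l^+$. By (R1),
$$w\le W_T\Big(\sum\xi_l\Big)\le\sum W_T(\xi_l)\le\sum w_l.$$
This is the first claim. For the second there are two cases.

*Case 1: $w_l=b\lambda_l^+\log t_l$ for every $l$.* Let $u_l=t_l/T\in[T^{-\kappa},1]$. By concavity, $\log u_l\ge-2\kappa(1-u_l)\log T$. Hence
$$w_l-W_T(\xi_l)\ge b(1-2\kappa)|\lambda_l|(1-u_l)\log T.$$
Subtracting (R1) from (R2) gives $\sum|\lambda_l|(1-u_l)\ge\nu_--6\kappa n$. The claim follows from $b\nu_-\ge1+\delta$.

*Case 2: $w_l=\xi_l^\sigma$ for some $l$.* Let $\xi_1$ be the largest such $\xi_l$. Then $w_1\ge T^{\sigma/2}$. If $n=1$ we are done, since $w\le b\log^3T$. If $\xi_1^{\sigma-1}\ge2b\log T/T$ we are also done, since $W_T(\xi_1)\le w_1/2$.

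In the remaining situation, $\xi_1^{\sigma-1}\xi_l\le2w_l$ for every $l$. So
$$w\le\xi_1^\sigma+\sigma\xi_1^{\sigma-1}\sum_{l\ge2}\xi_l\le w_1+2\sigma\sum_{l\ge2}w_l,$$
and $\Omega\ge(1-2\sigma)w_2$. ∎

**Terms with $n\ge2$.** Combine (11), (15) and Lemmas 6–8. Each resonant term has $|I_{n,j}|_\lambda\le\eta^nT^{-n\delta+O(\kappa n)}e^{-w}$. The sum over packets, $j$ and $n$ is at most $\eta T^{-2\delta+O(\kappa)}e^{-w}$.

**Terms with $n=1$, $j\ne0$.** If the packet meets $J$, then (R1) and (R2) are incompatible. Otherwise (13) depends on $t$ through $e^{ik_0\nu t}$ times a polynomial. By Lemma 5, only $|\lambda|\ge\nu_--\kappa$ and $|k_0|\ge|\lambda|-\kappa$ matter.

For $|\lambda|\le\log^2T$, use Lemma 7 and the second part of Lemma 8. For larger $\lambda$, (14) supplies a factor $e^{-c\log^2T}$, and the first part of Lemma 8 suffices. The total is again at most $\eta T^{-2\delta+O(\kappa)}e^{-w}$.

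**The term $n=1$, $j=0$.** This term equals $K^T*m^+$, where
$$K^T(\tau)=-\langle X^\nu g_0',\chi^{\rm out}e^{\tau L}A\rangle.$$
Each product $X^\nu_{-k}A_k$ is $y^2$ times an analytic function. With $y_+=\max(y,0)$, we have $\|\chi_0y_+^2\|_2\lesssim1$ and $\|\chi^{\rm in}y_+^2\|_2\lesssim T_1^{-1}$ in the norms of §4. So Lemma 4(b) gives
$$|K^T(\tau)-K_A(\tau)|\lesssim(\eta+T_1^{-1})\langle\tau\rangle^{-1-\delta}.\tag{16}$$

The tail $\chi(\tau/\sqrt T)K^T$ has $L^1$ norm $O(T^{-\delta/2})$. The extra cutoff does not affect the proof of (R1). Use the second bound in (11), then (15) and Lemma 8. The tail contributes at most $\eta T^{-3\delta/2+O(\kappa)}e^{-w}$.

The rest of $K^T$ is supported in $[0,2\sqrt T]$, so there we may replace $m^+$ by $m$. Convolution commutes with $\Pi_\lambda$ and $P$. The weights in (H) vary by a factor $1+o(1)$ over this distance. After subtracting $K^\flat*m$, the estimates (H) and (16) give the bound stated in Proposition 3.

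### 5.3 Near the centre

In case (B), $F(t)$ is constant near the centre and $A_0=0$, so $\langle F,\chi^{\rm in}A\rangle=0$. Assume case (A). We claim that
$$|F_j(t_0,\nu)|\lesssim\eta\,T^{-(1-2\kappa)|j|}\qquad\text{for }y\le2/T_1,\quad1\le|j|\le T^{3\sigma}.\tag{17}$$

Treat $z$ and $\zeta=\bar z$ as independent variables. Then $\dot z=\frac i2\nu z+O(|m|(|z|+|\zeta|))$, with $\nu$ a function of $z\zeta$, and similarly for $\zeta$. Start at time $t_0$ from $(\varrho e^{i\theta},\varrho e^{-i\theta})$, where $\varrho$ is real, $\varrho^2\lesssim1/T_1$ and $|\operatorname{Im}\theta|\le(\frac12-\kappa)\log T$. This point has size $r\lesssim T^{-\kappa/2}$.

Going backward, $|z\zeta(s)-\varrho^2|\lesssim r^2\int_s^\infty|m|$. By (6) and continuity, the trajectory stays within $O(\eta r)$ of the free rotation. Let $\Phi$ and $\Phi^0$ be the true and free endpoints at time $0$. Then $F(t_0)-F_*=F^{\rm in}(\Phi)-F_*(\Phi^0)$.

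Replace both functions by their Taylor polynomials at the centre, of degree less than $2|j|$. For real $\theta$ the error is $O(\eta(C|j|^\gamma\varrho)^{2|j|})$. The polynomial expression is holomorphic and $O(\eta)$ in the whole $\theta$-strip. Shifting the contour proves (17).

Now consider (13), with the field in slot $l$ replaced by $\Pi_{\lambda_l}m$. Let $d=(|j|+|\mathbf k|)/2$, a positive integer. Cauchy's estimates for (3) on discs of radius $1/T_1$ give
$$|a_{\mathbf k}|\le T^{O(\kappa)(n+1)}\,T_1^n\,(C/T_1)^{|\mathbf k|}.$$
The $\nu$-interval has length $2/T_1$. By (17) and (H), the term is at most
$$\eta\,T^{-1-2d-n/2+O(\kappa)(n+d)}\prod e^{-w(T,\lambda_l)}.$$

To locate its frequencies, substitute $s_l-t_0=(t-t_0)u_l$. The integrand becomes a polynomial in $t$ times a wave of frequency $\sum\lambda_l'u_l+\nu\sum k_lu_l$. Every partial sum $k_0+\dots+k_l$ has modulus at most $d$. Abel summation then gives $|\sum k_lu_l|\le d$. By Lemma 5 we may assume $|\lambda|\le\sum|\lambda_l|+d+\kappa(n+1)$, and hence
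$$w\le\sum w(T,\lambda_l)+\big(bd+O(\kappa)(n+1)\big)\log T.$$

Since $2-b\ge\frac12+2\delta$, the first bound in (11) shows that the term contributes at most
$$\eta\,T^{1-(n+d)/2-2\delta d+O(\kappa)(n+d)}e^{-w}.$$
There are $T^{O(\kappa)(n+d)}$ terms with given $(n,d)$. Those with $n+d\ge2$ therefore sum to at most $\eta T^{-2\delta+O(\kappa)}e^{-w}$.

Only $n=0$, $d=1$ remains:
$$u=\sum_\pm\int F_{\mp1}(t_0)\,\chi^{\rm in}A_{\pm1}\,e^{\pm i\nu(t-t_0)}\varpi\,d\nu.$$
Here $|u|+|u'|\le\eta T^{-3+O(\kappa)}$. The operator $P$ produces the factor $1-\nu^2$, so $|Pu|\le\eta T^{-4+O(\kappa)}$. Thus $[u]\le\eta T^{-b-2\delta+O(\kappa)}$, while $w\le(b+O(\kappa))\log T$. The second bound in (11) completes the proof of Proposition 3. ∎

## 6. Proof of Theorem 1

### Step 1: the mean of $\Gamma$

Let $A=\Gamma-\Gamma_0$ and $A^\sharp=X\Gamma_0$. Both have zero angular mean, and $\frac d{dt}\langle F,\Gamma_0\rangle=m\,u_{A^\sharp}$. Hence $\langle F(t),\Gamma\rangle-1=u_\infty+u(t)$, where
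$$u_\infty=\langle F^{\rm in},\Gamma_0\rangle-1+\int_0^\infty m\,u_{A^\sharp},\qquad u(t)=u_A(t)-\int_t^\infty m\,u_{A^\sharp}.\tag{18}$$

These moments extend holomorphically to $S$: follow the characteristics to a real time, then along a complex segment of length less than $c_0$. By (7), the moments $u_{A^\sharp}$ and $\langle F,\Gamma\rangle-1$ are bounded on $S$ by
$$C\big(\varepsilon+|\mu-1|+\|m\|_{L^1}+c_0\eta\big),\tag{19}$$
with $C$ independent of small $c_0$.

Apply Proposition 3 to $A^\sharp$ with $\tau_0=0$, and decompose $m$ and $u_{A^\sharp}$ using (5). Frequencies add in a product and $w(T,\cdot)$ is subadditive. So
$$|\Pi_\lambda(m\,u_{A^\sharp})(T)|\lesssim\eta\,T^{-3-2\delta+O(\kappa)}e^{-w(T,\lambda)},$$
and the same holds for its derivative. Integrate from $T$ to $\infty$, using that $w$ increases in time. The jump at $t=0$ contributes negligibly. We conclude that Proposition 3 also holds with $u$ in place of $u_A$.

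Next, at $\varepsilon=0$ and $\mu=1$ we have $\dot F:=\partial_\mu F^{\rm in}=(v^2G'-G)/2$. Integration by parts gives $\langle\dot F,\Gamma\rangle=-1$. Since $v^2/2=h_1-1+\Gamma$, formula (4) gives $\langle\dot F,A\rangle=\langle G',A^2\rangle=D(0)-1$. Therefore
$$u_\infty=-D(0)(\mu-1)+O(\varepsilon+\eta^2).\tag{20}$$

### Step 2: a fixed point

The Paley–Wiener theorem [12, Ch. 2] says that if $K\in L^1(\mathbb R_+)$ and its Laplace transform omits the value $1$ on $\operatorname{Re}z\ge0$, then $\mathcal R=K+K*\mathcal R$ has a solution $\mathcal R\in L^1(\mathbb R_+)$. By (P), this applies here.

Approximate $\mathcal R$ in $L^1$ by $Q$, a real polynomial times $e^{-t}$, and take $\tau_0$ large. With $H=K^\flat+Q*K^\flat-Q$, we can arrange
$$\|H\|_{L^1}+(1+\|Q\|_{L^1})\|K-K^\flat\|_{L^1}\le1/20.$$

Choose, in this order, $c_0$ small, $\Lambda_0$ and $T_0$ large, and $\rho$ small. Put $\eta=\varepsilon/\rho^3$, with $\varepsilon$ sufficiently small. Let $\mathcal S$ be the set of pairs $(\mu,m)$ such that
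$$|\mu-1|\le\rho^2\eta,\qquad m\text{ satisfies (H)},\qquad|m(t)|\le\rho\eta e^{\Lambda_0t}\ \text{ for }t\ge0.$$
This set is convex, and compact for locally uniform convergence on $S$. Define
$$\tilde\mu=\mu+u_\infty/D(0),\qquad\tilde m=u+Q*(u-m).$$
The map is continuous, by (6) and dominated convergence. We check that it preserves $\mathcal S$.

* By (20), $|\tilde\mu-1|\le C(\varepsilon+\eta^2)\le\rho^2\eta$.
* By (7) and (20), $|\tilde m(t)|\le C\rho^2\eta+C\int_0^t|m|\le\rho\eta e^{\Lambda_0t}$.
* By (6) and the last constraint in $\mathcal S$, the $L^1(\mathbb R_+)$ and $L^\infty(\mathbb R_+)$ norms of $m/\eta$ tend to $0$ with $\rho$. Also $\sup_S|Q*a|\le C(\sup_{\mathbb R_+}|a|+c_0\sup_S|a|)$. So (19) gives $|\tilde m|\le\eta$ on $S$.
* Put $r=u-K^\flat*m$, so that $\tilde m=r+Q*r+H*m$. The kernels $Q$ and $H$ decay exponentially, and the weights are almost constant over distances $\sqrt t$. Proposition 3 therefore gives the second bound in (H) for $t\ge T_0$.
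* For $t\le T_0$ only finitely many $\lambda$ occur. That bound then follows from $|\tilde m(s)|\le\eta\min(1,\rho e^{\Lambda_0s})$ when $\rho$ is small.

Schauder's theorem gives a fixed point. There $u_\infty=0$ and $(u-m)+Q*(u-m)=0$, so $u=m$. Hence $1+m=\langle F,\Gamma\rangle$. By uniqueness, $F$ is the rescaled solution of (1), and $M_\infty=\mu$. In case (B), the bound $[m]\lesssim\eta t^{-\delta-b\nu_-}$ gives the required decay.

### Step 3: the rate $t^{-3}$ in case (A)

By (H) and (5), $m-\sum_{|\lambda|<2}\Pi_\lambda m=O(\eta\langle t\rangle^{-3})$. Fix $|\lambda|<2$ and return to the decomposition of §5.

The outer terms other than $n=0$ and $(n,j)=(1,0)$ were estimated through their suprema. Their contribution to $\Pi_\lambda m(T)$ is $O(\eta T^{-2}e^{-w})=O(\eta T^{-3})$. The integral in the formula (18) for $u$ is $O(\eta T^{-4})$.

For the inner term, apply (12) once, with datum $g$ and field $m^+$. By (3), $Xe^{\tau L}\chi^{\rm in}A$ has $L^1$ norm at most $T^{-2+O(\kappa)}$ for $\tau\le2T$. So the inner term equals $\langle g,e^{tL}\chi^{\rm in}A\rangle+O(\eta T^{-3})$. Together with the outer term $n=0$, it gives
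$$\langle g,e^{tL}A\rangle=\sum_{k\ne0}\int_{\nu\le1}g_{-k}A_k\,e^{ik\nu t}\varpi\,d\nu.$$

Both $g_{-k}$ and $A_k$ vanish at $\nu=1$. Interpolating Lemma 4(a) and (b) gives $|\partial_\nu^r(g-F_*)|\le C_r\eta T^{r-1}$ for $r\ge1$. Integrate by parts a large fixed number $r$ of times. Each boundary term is $O(\eta T^{-3})$, and the remainder is $O(\eta T^{-\kappa r})$.

Finally $K*(m-m^+)=O(\eta T^{-3})$ on $J$. With (16), we obtain
$$|\Pi_\lambda(m-K*m)(T)|\lesssim\eta T^{-3}+\eta\sup_{t\in J}\int_{T_1}^t\langle t-s\rangle^{-1-\delta}|m(s)|\,ds.$$

Let $\omega(t)=\min(\langle t\rangle,n)^3$ and $\mathcal N=\sup\omega|m|<\infty$. Since $3\kappa<\delta$, the right side is $O(\eta(1+\mathcal N)/\omega(T))$, uniformly in $n$. For bounded or negative $T$ this bound is immediate.

We also have $\mathcal R=O(\langle t\rangle^{-3})$. To see this, differentiate $\widehat{\mathcal R}=\widehat K/(1-\widehat K)$ three times, and use $\mathcal R,\ tK\in L^1$ and $\langle t\rangle^3K\in L^\infty$. Since $\Pi_\lambda m=(1+\mathcal R*)\Pi_\lambda(m-K*m)$, it follows that $\mathcal N\lesssim\eta+\eta\mathcal N$. Letting $n\to\infty$ gives $|m|\lesssim\eta\langle t\rangle^{-3}$.

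### Step 4: scattering

We have $F(t,\varphi+\nu t,\nu)=F^{\rm in}(\varphi+\Theta(0),\nu+Y(0))$, where
$$Y(s)=-\int_s^tmX^\nu,\qquad\Theta(s)=-\int_s^t(Y+mX^\varphi).$$
This system is a contraction in the sup norm, because $\int\langle s\rangle|m|$ is small. Replacing $t$ by $t'>t$ changes it by $O(\int_t^\infty\langle s\rangle|m|)=O(\varepsilon\langle t\rangle^{2-p})$. This proves the uniform convergence.

By the Riemann–Lebesgue lemma, $F(t)$ converges weakly to the angular mean of the limit. In the original variables this is a function of $h_{M_\infty}$ with magnetization $M_\infty$, hence a steady state. ∎

## 7. Proof of Theorem 2

We make the tail $t^{-3}e^{it}$ produce an echo on the orbit $\nu=1/2$. Use the coordinates of §2 with $\nu_-=2/5$, and take
$$f_1=\big(y\,\vartheta(y/r)+r\,\vartheta(20(\nu-\tfrac12))\big)(1+\cos\varphi),$$
with $r$ small. Suppose the conclusion fails. Then, along a sequence $\varepsilon\to0$, there are $\mu=1+O(\varepsilon)$ such that $|m|\le C_0\varepsilon\langle t\rangle^{-3}$. Step 4 above applies, so $u_\infty=0$ and $m=u$ in (18). We pass to subsequences freely.

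**The tail.** Let $\Sigma(t)=\langle F^{\rm in},e^{tL}A\rangle$. Integration by parts gives
$$\Sigma=\varepsilon t^{-3}(\alpha e^{it}+\text{c.c.})+O(\varepsilon t^{-4}),\qquad K=t^{-3}(\beta e^{it}+\text{c.c.})+O(t^{-4}).$$
The computation of (20) gives $|\mu-1|\le Cr\varepsilon+O(\varepsilon^2)$. The jet of $f_1$ at the centre does not depend on $r$. Hence $|\alpha|\ge c$ and $\|\Sigma\|_{L^1}\le Cr\varepsilon$ for small $\varepsilon$, with $c,C$ independent of $r$ and $C_0$.

On bounded intervals $m=\Sigma+K*m+O(\varepsilon^2)$. With the assumed decay, this gives $\|m\|_{L^1}\le Cr\varepsilon+o(\varepsilon)$. So if $r$ is fixed small enough,
$$\alpha_*:=\lim\Big(\alpha+\beta\varepsilon^{-1}\int_0^\infty m(s)e^{-is}ds\Big)\ne0.$$

**Expansion at times $t\asymp T:=1/\varepsilon$.** Define $m^+$ and $g$ using $T_1=T^{9/10}$. Then $\|m^+\|_{L^1}\lesssim T^{-2.8}$ and $\|m^+\|_\infty\lesssim T^{-3.7}$. Expanding the proof of Lemma 4(a) to first order gives $g=F_*+\varepsilon g^1+g^2$, where
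$$\varepsilon g^1=F^{\rm in}-F_*-\int_0^\infty(m-m^+)(s)\,e^{sL}XF_*\,ds,\qquad|\partial_\nu^ng^2|\le C_n\varepsilon^2T_1^n.$$
The functions $g^1$ are uniformly Lipschitz, so we may assume they converge uniformly.

Apply (12) twice. The terms of order zero with $\varepsilon g^1$, and of order one with $F_*$, add up to exactly $\Sigma+K*m$. The following terms are $o(T^{-4})$.

* *The integral in (18).* By Step 4, $u_{A^\sharp}(s)=O(\varepsilon/t_1)+O_{t_1}(\varepsilon/s)$ for every fixed $t_1\le s$. This is $o(\varepsilon)$ for $s\gtrsim T$.
* *The remainder of order two.* Write the solution as $F_*+O(\varepsilon)$ and move one $X$ onto $F_*$. The bound is $\|m^+\|_{L^1}^2(T+\varepsilon T^2)$.
* *The term of order zero with $g^2$.* Integration by parts as in Step 3 gives $O(\varepsilon^2T_1T^{-3})$.

For $\tilde g=g^1$ or $g^2$, the term of order one has kernel
$$\sum_{k,\ \ell\ne0}\int_{\nu\le1}\tilde g_{k-\ell}\big[i\ell(t-s)X^\nu_{-k}A_\ell+i\ell X^\varphi_{-k}A_\ell+X^\nu_{-k}A_\ell'\big]e^{i\nu(\ell t-ks)}\varpi\,d\nu.$$
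For $g^2$, each summand is at most $C_n\varepsilon^2e^{-c(|k|+|\ell|)}\big(1+T\langle(\ell t-ks)/T_1\rangle^{-n}\big)$, for any $n$. This contributes $O(T^{-4.1})$. For $g^1$, the last two terms in the bracket contribute $O(\varepsilon\|m^+\|_\infty\log T)$.

For the first term put
$$p_{k\ell}=i\ell X^\nu_{-k}A_\ell\,g^1_{k-\ell}\,\varpi\,\mathbf 1_{\nu\le1},\qquad H_{k\ell}(\xi)=\int p_{k\ell}\,e^{i\nu\xi}d\nu.$$
The formula for $g^1$ and (3) give $|H_{k\ell}(\xi)|\lesssim e^{-c(|k|+|\ell|)}\langle\xi\rangle^{-3}$. Unless $0<\ell/k<1$, we have $|\ell t-ks|\ge t-s$, and the contribution is $O(\varepsilon\|m^+\|_\infty)$. The range $s<\ell t/2k$ contributes $O(\varepsilon T^{-2}\|m^+\|_{L^1})$. Thus
$$m=\Sigma+K*m+\varepsilon\sum_{0<\ell/k<1}\int_{\ell t/2k}^t(t-s)H_{k\ell}(\ell t-ks)\,m^+(s)\,ds+o(T^{-4}).\tag{21}$$

**The limit.** For rational $\lambda>0$, let $a_\lambda(\tau)$ be a weak-$*$ limit of $\varepsilon^{-1}t^3e^{-i\lambda t}m(t)$, with $t=\tau/\varepsilon$. Then $|a_\lambda|\le C_0$.

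In (21), split $K*m$ at $t/2$, and substitute $\xi=\ell t-ks$ in the sum. Dominated convergence and Fourier inversion give
$$D(2i\lambda)\,a_\lambda(\tau)=\alpha_*\mathbf 1_{\lambda=1}+2\pi\tau\sum_{k>\ell\ge1}\frac{k(k-\ell)}{\ell^3}\,p_{k\ell}(\lambda/\ell)\,a_{k\lambda/\ell}(\ell\tau/k),$$
where $p_{k\ell}$ now denotes the limit as $\varepsilon\to0$.

By (P), the function $Z(\tau)=\sup_{\lambda>1}\|a_\lambda\|_{L^\infty(0,\tau)}$ satisfies
$$Z(\tau)\le C\tau\sum_{k\ge2}e^{-ck}Z\big((1-1/k)\tau\big).$$
So $Z$ vanishes for small $\tau$. Suppose it vanishes on $(0,\tau_*)$. Slightly beyond $\tau_*$, only very large $k$ contribute, so $Z\le Z/2$ there. Hence $Z\equiv0$.

It follows that $a_1=\alpha_*/D(2i)$ is a nonzero constant. For $\lambda=1/2$ the support forces $\ell=1$, and then only $k=2$ contributes:
$$D(i)\,a_{1/2}(\tau)=4\pi\tau\,p_{21}(1/2)\,a_1.$$
Now $p_{21}(1/2)\ne0$, because $\Gamma_1\Gamma_{-2}\ne0$ and $g^1_1(1/2)\to r/2$. Thus $a_{1/2}$ is unbounded, contradicting $|a_{1/2}|\le C_0$. ∎
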